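\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\sF{\mathsf{F}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cN{\mathcal{N}}
\newcommand\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A quasipolynomial inverse theorem for the Gowers uniformity norms on arbitrary finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an inverse theorem with quasipolynomial bounds for the Gowers norm $U^{s+1}(G)$, for every $s$ and every finite abelian group $G$. A $1$-bounded function of norm at least $\eta$ has correlation $\exp(-\log^{O_s(1)}(2/\eta))$ with a projected nilsequence of degree $s$ and dimension $\log^{O_s(1)}(2/\eta)$. The bounds do not depend on the rank, the exponent or the prime divisors of $G$. For general $s$, bounds of this strength were obtained by Leng, Sah and Sawhney for the integers, and by Mili\'cevi\'c for vector spaces of high characteristic.
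\end{abstract}

\section{Introduction}

The subject of this paper is the inverse problem for Gowers norms of every order. We seek bounds that are both efficient and independent of the ambient group.

\subsection{The inverse problem}

\begin{definition}[Uniformity norms]
Let $G$ be a finite additive group and let $f\colon G\to\C$. Write $\Delta_hf(x):=f(x+h)\overline{f(x)}$. For $d\geq1$ we set
$$\|f\|_{U^d(G)}:=\big(\E_{x,h_1,\dots,h_d\in G}\Delta_{h_1}\cdots\Delta_{h_d}f(x)\big)^{1/2^d}.$$
\end{definition}

These norms are due to Gowers \cite{gowers}. An inverse theorem identifies the functions $|f|\leq1$ with $\|f\|_{U^{s+1}(G)}\geq\eta$. Jamneshan and Tao \cite{jt} proved such a theorem for $s=2$ on all finite abelian groups, extending the odd order case treated by Green and Tao \cite{gt}. They conjectured that for every $s$ the function $f$ correlates with a degree $s$ nilsequence whose complexity is bounded independently of $G$. The earlier results closest to ours are the following.
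\begin{itemize}
\item[(i)] For the integers the inverse theorem is due to Green, Tao and Ziegler \cite{gtz}. Manners \cite{manners} gave doubly exponential bounds, and Leng, Sah and Sawhney \cite{lss} gave quasipolynomial bounds.
\item[(ii)] For $\mathbb{F}_p^n$ it is due to Bergelson, Tao and Ziegler \cite{btz,tz}. When $p>s$, Gowers and Mili\'cevi\'c \cite{gm} made it quantitative, and Mili\'cevi\'c \cite{mil-uk} obtained quasipolynomial bounds. Jamneshan, Shalom and Tao \cite{jst} proved a qualitative theorem for groups of bounded exponent.
\item[(iii)] For $s=3$, Mili\'cevi\'c \cite{mil-u4} developed a quantitative theory on general groups, and Green and Peluse \cite{gp} gave polynomial bounds on $\mathbb{F}_p^n$.
\item[(iv)] For general $G$ and $s$, Candela, Gonz\'alez-S\'anchez and Szegedy proved an inverse theorem in terms of \emph{projected} nilsequences, that is, nilsequences on a finite extension of $G$ \cite{cgs-proj}. They subsequently proved the Jamneshan--Tao conjecture \cite{cgs-jt}. Both results are qualitative.
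\end{itemize}

\subsection{The main result}

Only one family of nilmanifolds will be needed. We use the terms \emph{filtered nilmanifold} and \emph{polynomial map} as in \cite{jt}.

\begin{definition}[Triangular nilmanifolds]\label{tri}
Let $w_0=0$ and $w_1,\dots,w_N\in\{1,\dots,s\}$. For $i\geq1$, let $H_i$ be the group of real matrices $(g_{ab})_{0\leq a,b\leq N}$ that agree with the identity except at entries with $w_a-w_b\geq i$. Put $H_w=H_0=H_1$, and let $\Gamma_w$ be the subgroup of integer matrices. Then $H_w/\Gamma_w$ is a filtered nilmanifold of degree at most $s$. We give it the right-invariant metric in which the matrix units $E_{ab}$ are orthonormal.
\end{definition}

\begin{theorem}[Quasipolynomial inverse theorem for $U^{s+1}(G)$]\label{main}
For each $s\geq1$ there is a constant $C$ with the following property. Let $G$ be a finite abelian group, let $0<\eta\leq1/2$, and put $K:=\log^C(2/\eta)$. Let $f\colon G\to\C$ satisfy $|f|\leq1$ and $\|f\|_{U^{s+1}(G)}\geq\eta$. Then there are
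\begin{itemize}
\item a finite abelian group $G'$ of the same rank and a surjective homomorphism $\tau\colon G'\to G$,
\item a triangular nilmanifold with $N\leq K$ and a polynomial map $g\colon G'\to H_w/\Gamma_w$,
\item a function $F\colon H_w/\Gamma_w\to\C$ with $|F|\leq1$ and Lipschitz constant at most $e^K$,
\end{itemize}
such that
$$\big|\E_{x\in G'}f(\tau(x))\overline{F(g(x))}\big|\geq e^{-K}.$$
\end{theorem}

The nilsequences that we construct are obstructions to uniformity, again with quasipolynomial bounds (Lemma \ref{cells}). They therefore characterise the functions of large norm up to quasipolynomial losses.

\begin{remark}
Theorem \ref{main} has the projected form of \cite{cgs-proj}, though we give no bound on the exponent of $G'$. We do not show that one can take $G'=G$ with these bounds, as a quasipolynomial version of the Jamneshan--Tao conjecture would require.
\end{remark}

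\subsection{Method of proof}

We regard $f$ as a periodic function on $V:=\Z^n$. Averages over $V$ are taken modulo any common period of the functions involved. We write $e(\theta):=e^{2\pi i\theta}$. A \emph{polynomial} on $V$ with values in an abelian group is a finite sum $\sum_\alpha c_\alpha\binom{x}{\alpha}$. Theorem \ref{main} will follow from two results.

\begin{theorem}[Reduction to bounded period]\label{reduce}
There is $Q=Q(s)$ such that the following holds. If $f\colon V\to\C$ is periodic and $1$-bounded with $\|f\|_{U^{s+1}}\geq\eta$, then there is a nilsequence $\chi$, of the complexity described in Theorem \ref{main}, such that
$$\E_x|\E_y(f\overline\chi)(x+Qy)|^2\geq\exp(-\log^{O_s(1)}(2/\eta)).$$
\end{theorem}

\begin{theorem}[Bounded period]\label{bounded}
If $f\colon V\to\C$ is $1$-bounded of period $Q$ and $\|f\|_{U^{s+1}}\geq\eta$, then there are $Q'=O_{s,Q}(1)$ and a polynomial $P\colon V\to\frac1{Q'}\Z/\Z$ of degree at most $s$ with
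$$|\E_xf(x)e(-P(x))|\geq\exp(-\log^{O_{s,Q}(1)}(2/\eta)).$$
\end{theorem}

Both rest on Theorem \ref{structure}, which expresses an approximately multilinear map through polylogarithmically many nested brackets. As in \cite{gowers,gm}, this is applied to the large Fourier coefficients of the derivatives of $f$. The resulting bracket form must then be integrated. Integration involves a division by $s!$, and dividing in $\R$ gives Theorem \ref{reduce}.

The remaining torsion cannot be removed by symmetry alone, since an approximately symmetric form can be far from every symmetric form \cite{mil-sym}. We make the form invariant under larger and larger Young subgroups, returning to $f$ at each stage. The key step turns an approximate $2$-cocycle into an exact one, by applying the Hurewicz theorem to a finite simplicial set built from its derivatives.

No higher order inverse theorem is assumed, but several ideas are borrowed. Proposition \ref{freiman} combines a variant of the abstract Balog--Szemer\'edi--Gowers theorem of Mili\'cevi\'c \cite{mil-uk} with the sampling argument of Croot and Sisask \cite{cs}. Hierarchies of error terms, and the averaging of bounded cocycles, come from Manners \cite{manners}. Section \ref{models} builds on Bogdanov and Viola \cite{bv}, Kaufman and Lovett \cite{kl}, and the relative regularisation of Lampert and Ziegler \cite{lz}. It also contains a robust form of the splitting theorem for free nilspaces \cite{cgs-free}. Lifting to a lattice in order to integrate is already the key step in \cite{jt}.

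\subsection{Notation}\label{notation}

Throughout, $L$ is a sufficiently large parameter, eventually a large multiple of $\log(2/\eta)$. Degrees and numbers of variables are $O(1)$. We use the following terms.
\begin{itemize}
\item A number is \emph{short} if it is at most $L^{O(1)}$. A sum or list is short if its length is.
\item A set is \emph{small} if it has at most $\exp(L^{O(1)})$ elements.
\item A correlation or probability is \emph{large} if it is at least $\exp(-L^{O(1)})$. A set of large density is \emph{dense}.
\item \emph{Almost all} and \emph{a.e.} allow an exceptional proportion $e^{-cL}$, with $c>0$ a constant.
\end{itemize}
The constants in a conclusion depend only on those in the hypotheses. In particular they do not depend on $n$, or on any period not declared to be $O(1)$. We write $W(\cdots)$ for a small set depending only on the displayed arguments; it may change from line to line.

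A \emph{cylinder function} of $x_1,\dots,x_k$ is a product of $1$-bounded functions each of which omits a variable. A \emph{cylinder set} is an intersection of sets each of which omits a variable. A $1$-bounded function is \emph{biased} if it has large correlation with a cylinder function. By the Gowers--Cauchy--Schwarz inequality, this means that its box norm is large. Thus $f(x_1+\dots+x_k)$ is biased if and only if $\|f\|_{U^k}$ is large. The following facts are immediate by averaging.
\begin{itemize}
\item[(B1)] If $F,F'$ are biased, then so is $F(x)F'(x+a)$ for some $a$.
\item[(B2)] A biased function remains biased when a variable is replaced by a sum of several variables, or by $a+mx_i$ for given $m$ and suitable $a$.
\item[(B3)] Call $\nu$ \emph{cylindrical} if there is a small partition into cylinder sets, on each of which $\nu$ is a sum of functions omitting a variable. If $F$ is biased, then so is $Fe(\nu)$.
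\end{itemize}

\section{Approximate homomorphisms into normed groups}

A \emph{norm} on an abelian group $Z$ is a symmetric subadditive function $Z\to[0,\infty]$ vanishing at $0$. An element is \emph{near} a set if its distance from the set is short, and $z\approx z'$ means that $z$ is near $z'$. A \emph{progression} is a set $\{\sum_{j\leq r}n_jv_j:|n_j|\leq R\}$ with $r,R$ short. In this section $H$ is a finite abelian group, and $\delta T(h,h'):=T(h+h')-T(h)-T(h')$.

\begin{lemma}[Packing and covering]\label{pack}\
\begin{itemize}
\item[(i)] Let $W$ be a random small subset of $Z$. The elements that are near $W$ with large probability are all near a single small set.
\item[(ii)] Every family of dense subsets of a finite set has a small subfamily such that each member has dense intersection with a member of the subfamily.
\item[(iii)] If $B\subset H$ is dense, there is a short list $y_j$ such that every $h\in H$ is $b-b'+\sum_j\eps_jy_j$ with $b,b'\in B$ and $\eps_j\in\{0,\pm1\}$.
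\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $r$ bound the distances, and take a maximal set of such elements with mutual distances above $2r$. Each $W$ is within $r$ of at most $|W|$ of them.

(ii) By Cauchy--Schwarz, among $\lceil4/\alpha\rceil$ sets of density at least $\alpha$, two meet in density at least $\alpha^2/2$. Take a maximal subfamily with no such pair.

(iii) This is Chang's argument. Take a maximal list for which the translates of $B$ by the subset sums are disjoint.
\end{proof}

We use two results from additive combinatorics. First, a dense bipartite graph has dense vertex sets $A,B$ such that each $a\in A$ and $b\in B$ are joined by a dense set of paths of length three \cite[Corollary 6.20]{tv}. Second, if $X\subset H$ has density $\alpha$, then $3X-3X$ contains a Bohr set of rank $\log^{O(1)}(2/\alpha)$ and radius $\gg\log^{-O(1)}(2/\alpha)$. This is Sanders's theorem \cite{sanders}; see also \cite[Theorem 1.3]{ks}.

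\begin{proposition}[Freiman theorem in a normed group]\label{freiman}
Let $T_0,T_1,T_2\colon H\to Z$ satisfy $T_0(a)+T_1(b)\approx T_2(a+b)$ on a dense set $\Omega\subset H^2$. An \emph{expression for $h$} is a short sum $\sum\pm T_0(a_i)$ with $\sum\pm a_i=h$.
\begin{itemize}
\item[(i)] One can choose expressions $T(h)$ for all $h$ so that $\delta T$ is everywhere near a small set, and $T-T_0$ is near a small set on a dense subset of the first projection of $\Omega$.
\item[(ii)] One can choose expressions $\tilde T(h)$ for all $h$ so that $\delta\tilde T$ is everywhere near a progression generated by expressions for $0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Take $A,B$ as above for the graph $\Omega$. A path $a,b',a',b$ gives
$$T_0(a)+T_1(b)\approx T_2(a+b')-T_2(a'+b')+T_2(a'+b).$$
By Lemma \ref{pack}(i), the left side is near $W(a+b)$. Varying $b$ and using the lemma again, $T_0(a)-T_0(a')$ is near a small set $W_1(a-a')$ for all $a,a'\in A$.

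Colour the pair $(a,a')$ by $d=a-a'$ and a nearby $z\in W_1(d)$. Call a colour popular if it occurs for a dense set of $a'$. At least half of the pairs have popular colours. So there are $a_0$ and a dense $A'\subset A$ such that $(a,a_0)$ has a popular colour for all $a\in A'$.

Let $(d_j,z_j)$, $j\in\Z/6\Z$, be popular colours or their negatives. For a dense set of tuples $(b_j)$,
$$\sum_jz_j\approx\sum_j\big(T_0(b_j+d_j)-T_0(b_{j+1})\big),$$
and this is near $\sum_jW_1(b_j+d_j-b_{j+1})$. The six arguments range over a dense subset of the tuples with sum $\sum d_j$. Hence $\sum z_j$ is near $W(\sum d_j)$. In particular $\sum_{i\leq3}(T_0(a_i)-T_0(a_i'))$ is near $W(\sum(a_i-a_i'))$ for $a_i,a_i'\in A'$.

Now write $h=a-a'+\sum\eps_jy_j$ with $a,a'\in A'$, and put $T(h):=T_0(a)-T_0(a')+\sum\eps_jT_0(y_j)$. The set of choices of $(\eps_j)$ is small, so both assertions follow, the second on $A'$.

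(ii) Let $\delta T$ lie within $r\geq1$ of a symmetric set $W\ni0$ of size at most $K$, with $K\geq2$. For a large constant $C$ put $\ell:=\lceil C\log K\rceil$, $\rho:=100\ell^2r$ and $m:=\lceil C\ell^4\rceil$. Define
$$\phi_a(h,z):=\min\big(1,\rho^{-1}\operatorname{dist}(z+T(a)-T(h+a),W)\big),\qquad\phi:=\E_a\phi_a.$$
These functions are $\rho^{-1}$-Lipschitz in $z$. By Hoeffding's inequality, at least half of the tuples $(a_j)\in H^m$ satisfy
\begin{equation}\label{sample}
\E_h\sup_z|\phi(h,z)-\E_j\phi_{a_j}(h,z)|\leq1/(10\ell),
\end{equation}
where $z$ ranges over the points within $2\ell r$ of $T(h)+2\ell W$. Fix a tuple such that $(a_j+x)$ satisfies \eqref{sample} for at least half of the $x\in H$. On a dense set $X$ of these $x$, each $T(a_j+x)-T(x)$ is within $r$ of a constant. For $x,x'\in X$ we then have
$$|\phi_{a_j+x}(h,z)-\phi_{a_j+x'}(h+x-x',z+T(x)-T(x'))|\leq2r/\rho.$$

A \emph{relation of length $k$} is an element $v=\sum_{i\leq k}(T(x_i)-T(x_i'))$ with $x_i,x_i'\in X$ and $\sum(x_i-x_i')=0$. Suppose that $k\leq\ell$. Starting from $\phi(h,T(h))\leq r/\rho$ and making $k$ shifts as above, we get $\E_h\phi(h,T(h)+v)<1$. So $v$ is within $\rho+r$ of $W+W$.

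Choose relations $v_1,v_2,\dots$ of length at most $9$ greedily, each at distance more than $2(\rho+r)$ from all $\{0,\pm1\}$-combinations of its predecessors. As long as $9t\leq\ell$, the subset sums of $v_1,\dots,v_t$ are close to distinct elements of $W+W$, so $2^t\leq K^2$. The process therefore stops. All relations of length at most $9$ are near one progression $P_1$.

Let $B(\theta)\subset3X-3X$ be the Bohr set of radius $\theta$ given by Sanders's theorem. For $b\in B(\theta)$ choose a representation $b=\sum_{i\leq3}(x_i-x_i')$, and put $T'(b):=\sum(T(x_i)-T(x_i'))$. Then $\delta T'$ is near $P_1$ wherever it is defined. Let $\theta':=e^{-L}\theta$. By Lemma \ref{pack}(iii) we can write each $h$ as $b+\sum_{j\leq t}\eps_jy_j$ with $b\in B(2\theta')$ and $t$ short. Put $\tilde T(h):=T'(b)+\sum\eps_jT(y_j)$.

Every value of $\delta\tilde T$ is near $v(n)+O(1)P_1$, where
$$v(n):=\sum_jn_jT(y_j)-T'(n\cdot y),\qquad n\in[-3,3]^t,\quad n\cdot y\in B(6\theta').$$
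A maximal dissociated set of such $n$ has size $u$ with $2^u\leq(6u+1)^t$, so $u$ is short. Every other such $n$ is a $\{0,\pm1\}$-combination of these, and the corresponding partial sums in $H$ stay in $B(\theta)$. Hence $v(n)$ is near the same combination of the values of $v$, plus $O(u)P_1$.
\end{proof}

\section{The structure of approximately multilinear maps}

Let $S$ be an ordered index set and let $G=(\Z/N\Z)^n$. We regard functions on $G^S$ as periodic functions on $V^S$, and may replace $N$ by a multiple. For $J\subset S$ we write $x_J=(x_j)_{j\in J}$.

An \emph{$i$-line} $\ell$ consists of three points that agree off the $i$th coordinate and have $i$th coordinates $h,h',h+h'$. We write $\delta\Phi(\ell)$ for the value of $\Phi$ at the third point minus its values at the first two. The $i$-lines form a product space indexed by $S$, with $i$th factor $G^2$.

\begin{definition}[Null and tame functions]\
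\begin{itemize}
\item[(i)] A function $R$ from a product space indexed by $S$ to $Z$ is \emph{null} if $R(x)\in\sum_{i\in S}W(x_{S\setminus i})$ for every $x$. For $S=\emptyset$ this means $R=0$. The logarithm of the least possible bound on the sizes of these sets is the \emph{null norm}. It does not increase when $R$ is multiplied by an integer.
\item[(ii)] If $\cJ$ is a downward closed family of subsets of $S$, then $R$ has \emph{type $\cJ$} if $R(x)\in\sum_{J\in\cJ}W(x_J)$ for almost all $x$.
\item[(iii)] If $S=\emptyset$, every function is \emph{tame}. Otherwise $\Phi\colon G^S\to Z$ is tame if its slices $\Phi(\cdot,h)$ in the last variable are all tame, and the functions $\Phi(\cdot,h+h')-\Phi(\cdot,h)-\Phi(\cdot,h')$ are all near one small set in the null norm.
\end{itemize}
\end{definition}

Short sums of tame functions are tame, and likewise for null functions.

\begin{definition}[Bracket monomials]
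Put $[\,]:=1$ and $[\beta_1,\dots,\beta_r]:=\lfloor[\beta_1,\dots,\beta_{r-1}]\beta_r\rfloor$. A \emph{monomial} is a function
$$\mu(x)=[\beta_1(x_{I_1}),\dots,\beta_r(x_{I_r})]\,T(x_K)$$
on $V^S$. Here $S=I_1\sqcup\dots\sqcup I_r\sqcup K$, the $I_t$ are nonempty, the $\beta_t\colon V^{I_t}\to\Q$ are multilinear, and $T\colon V^K\to Z$ is multilinear. We allow $r=0$, and also $K=\emptyset$, in which case $T$ is a constant.
\end{definition}

\begin{theorem}[Structure of tame functions]\label{structure}
If $Z$ is finite, every tame $\Phi\colon G^S\to Z$ is the sum of a null function and a short sum of monomials.
\end{theorem}

\subsection{Preparatory lemmas}

\begin{lemma}\label{basic}\
\begin{itemize}
\item[(i)] If $\Phi$ is tame, then $\delta\Phi$ is null on the space of $i$-lines, for each $i$.
\item[(ii)] A tame function that agrees with a null function on a dense set is null.
\item[(iii)] Let $\mu$ be a monomial, and put $\mu_{>t}:=[\beta_{t+1},\dots,\beta_r]T$. On $i$-lines with $i\in I_t$,
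\begin{equation}\label{carry}
\delta\mu=\sum_{t'\geq t}c_{t'}\mu_{>t'},\qquad c_t=\delta[\beta_1,\dots,\beta_t],
\end{equation}
where $c_{t'}=O(1)$ is an integer depending only on the coordinates in $I_1\cup\dots\cup I_{t'}$. If $Z$ is finite, then $\mu$ is periodic and tame.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the definition by induction on $|S|$.

For (ii) we also induct. On a dense subset $E$, the summand of the null function corresponding to the last variable is a fixed function of the other variables. By Cauchy--Schwarz there are $h_0$ and a dense set $B$ such that the slices of $E$ at $h_0$ and $h$ meet densely for all $h\in B$. By induction $\Phi(\cdot,h)-\Phi(\cdot,h_0)$ is null for $h\in B$. By Lemma \ref{pack}(iii) and tameness, all slices of $\Phi$ are then near one small set of functions. So $\Phi$ is null.

For (iii), iterate the identity $\lfloor a+b\rfloor=\lfloor a\rfloor+\lfloor b\rfloor+\eps$, with $\eps\in\{0,1\}$, from the $t$th bracket outwards. A carry created in bracket $t'$ contributes $\mu_{>t'}$ and further carries. This gives \eqref{carry}.

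Let $D$ be a common denominator of the $\beta_t$. The residue of $[\beta_1,\dots,\beta_t]$ modulo $m$ is determined by those of $[\beta_1,\dots,\beta_{t-1}]$ and $x$ modulo $Dm$. This gives periodicity.

For tameness, allow the $I_t$ to be empty, so that slices of monomials are monomials. Apply \eqref{carry} with $i$ the last variable. A term with $I_1\cup\dots\cup I_{t'}=\{i\}$ is one of $O(1)$ fixed functions of the other variables. Every other term is null in those variables.
\end{proof}

A \emph{grid} $\gamma$ is a choice of $x_i^0,x_i^1$ and $x_i^2=x_i^0+x_i^1$ for each $i\in S$. It has points $x^\tau$, $\tau\in\{0,1,2\}^S$, and $O(1)$ lines. Given functions $\phi_\tau$, the \emph{defect} of a line is computed like $\delta$, using $\phi_\tau$ at $x^\tau$.

\begin{lemma}[From grids to tame functions]\label{grid}
Suppose that on a dense set $\Omega$ of grids, the defect of every line $\ell$ lies in $\sum_jW(\ell_{S\setminus j})$. Then there are a tame $\Phi$ and a null $\nu$ with $\phi_0(x^0)=(\Phi+\nu)(x^0)$ on a dense subset of $\Omega$.
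\end{lemma}

\begin{proof}
We first make the defects vanish. After pigeonholing, each defect is a sum of fixed functions of the $\ell_{S\setminus j}$. By Cauchy--Schwarz there is a grid $\gamma^*$ such that, for a dense set of $\gamma$, all the hybrids $(\gamma_\omega,\gamma^*_{S\setminus\omega})$ with $\omega\subset S$ lie in $\Omega$. Replace $\phi_\tau(x)$ by $\sum_\omega(-1)^{|S\setminus\omega|}\phi_\tau(x_\omega,x^{*\tau}_{S\setminus\omega})$. This changes $\phi_0$ by a null function, and all defects on these $\gamma$ become zero.

Now induct on $|S|$, the empty case being trivial. Let $h^0,h^1,h^2$ be the last coordinates of a grid, and let $\gamma'$ be the rest of it. For $t=0,1,2$ in turn do the following. Discard the pairs $(\gamma',h^t)$ that do not extend to $\Omega$ in a dense set of ways, and then the $h^t$ for which the remaining $\gamma'$ are not dense. Apply the induction hypothesis to the slice at each remaining $h^t$.

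We obtain tame functions $T_t(h)$, taken to be $0$ for unused $h$, and a dense $\Omega'\subset\Omega$. On $\Omega'$, the slice $\phi_{(0,t)}(\cdot,h^t)$ agrees at the first point of $\gamma'$ with $T_t(h^t)$ plus a null function. Keep only the $(h^0,h^1)$ whose fibre in $\Omega'$ is dense, and then only the $h^0$ with a dense set of such $h^1$. For these pairs $T_2(h^2)-T_0(h^0)-T_1(h^1)$ is null, by Lemma \ref{basic}(ii). Apply Proposition \ref{freiman}(i) in the null norm, and put $\Phi(\cdot,h):=T(h)$.
\end{proof}

For a small set $W$, we write $\langle W\rangle$ for the small set of signed sums of elements of $W$ of at most some short length.

\begin{lemma}[Reducing the defects to a progression]\label{short}
Let $\Lambda$ map $G^I$ to a normed group. Suppose that in each direction $\delta\Lambda$ is a.e. near a small set $W$.
\begin{itemize}
\item[(i)] There is $\Lambda^\sharp$, whose values are signed sums of $O(1)$ values of $\Lambda$, such that $\Lambda^\sharp-\Lambda$ is a.e. near $\langle W\rangle$ and $\delta\Lambda^\sharp$ is everywhere near $\langle W\rangle$.
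\item[(ii)] There is $\Lambda'$ such that $\Lambda'-\Lambda^\sharp$ takes values in $\langle W\rangle$ and $\delta\Lambda'$ is everywhere near a progression with generators in $\langle W\rangle$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $D(y;u)$ be the alternating sum of $\Lambda$ over the box $\prod_i\{u_i,u_i+y_i\}$. For fixed $y$, resampling $u_i$ changes $D(y;u)$ by a signed sum of $O(1)$ values of $\delta\Lambda$ at uniformly random lines. So we can choose $u(y)$ such that $\Lambda^\sharp(y):=D(y;u(y))$ is near $D(y;u)+\langle W\rangle$ for almost all $u$. The claim about $\delta\Lambda^\sharp$ follows because $D$ is additive under concatenation of boxes. For random $(y,u)$, the difference $D(y;u)-\Lambda(y)$ is again a signed sum of $O(1)$ values of $\delta\Lambda$ at random lines.

(ii) All progressions below have generators in $\langle W\rangle$, so they form a small collection. We first show:
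\begin{itemize}
\item[($*$)] if $E\colon G^{I'}\to Z$ has all values near $\langle W\rangle$, and $\delta E$ has all values near a progression, then $E$ has all values near a progression.
\end{itemize}
By induction on $|I'|$, each slice $E(\cdot,h)$ has values near some progression. The same progression serves for a dense set of $h$, and Lemma \ref{pack}(iii) then deals with all $h$.

Now induct on $|I|$. For each $h$ we obtain $T_0(h)$, differing from $\Lambda^\sharp(\cdot,h)$ by a $\langle W\rangle$-valued function, whose defects are near a progression $P_h$. This progression is constant on a dense set $B$. Redefine $T_0(h)$ as $T_0(b)-T_0(b')+\sum\eps_jT_0(y_j)$, using Lemma \ref{pack}(iii). We may then assume that $P_h$ does not depend on $h$.

By ($*$), each function $\delta T_0(h,h')$ has values near a progression. One progression $P^*$ serves for a dense set of pairs. Give a function the norm equal to the least integer $t\geq0$ such that all its values lie within $t$ of $tP^*$. Apply Proposition \ref{freiman}(ii) in this norm, with $T_1=T_2=T_0$. The generators that it provides are expressions for $0$, so ($*$) applies to them. Therefore $(x,h)\mapsto\tilde T(h)(x)$ has defects near a progression in every direction. Its values are near $\Lambda^\sharp+\langle W\rangle$, and we round them to obtain $\Lambda'$.
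\end{proof}

A function $c$ on the lines of all directions is a \emph{cocycle} if it obeys three identities that hold for every $\delta\Lambda$. In each direction it satisfies $c(h,h')=c(h',h)$ and $c(h,h')+c(h+h',h'')=c(h,h'+h'')+c(h',h'')$. For distinct directions it satisfies $\delta_ic_j=\delta_jc_i$. Each identity has at most six terms.

\begin{lemma}[Integrating a bounded cocycle]\label{cocycle}
Let $r$ be short, and let $\mathcal K\leq\Z^r$ be generated by a short list of vectors with short entries. Let $c$ map the lines of $G^I$, with $I\neq\emptyset$, to vectors in $\Z^r$ with short entries. Suppose that $c$ is a cocycle modulo $\mathcal K$. Then
$$c\equiv\delta(\lfloor\beta\rfloor+v)\pmod{\mathcal K}$$
for a multilinear $\beta\colon V^I\to\Q^r$ and a periodic $v\colon V^I\to\Z^r$ with short entries.
\end{lemma}

\begin{proof}
First we find $b\colon V^I\to\Z^r/\mathcal K$ with $c=\delta b$. Suppose that $c$ already vanishes in the directions before $i$. Then $c_i$ is additive in those variables. Abelian extensions of $V$ split, so we can solve $\delta_ib=c_i$ when those variables are basis vectors. Extend $b$ multilinearly in them, subtract $\delta b$, and continue.

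Let a bar denote orthogonal projection to $\mathcal K^\perp$. Averaging the cocycle identity in the first direction gives $\bar c_1=\delta_1u$, where $u(h,\cdot):=-\E_{h'}\bar c_1(h,h',\cdot)$. The other components of $\bar c-\delta u$ are real, periodic and additive in the first variable, so they vanish. Thus $\beta:=\bar b-u$ is multilinear. The class $b-\lfloor\beta\rfloor$ has a representative $v$ with short entries, which we choose to depend only on the class.

Finally $\delta v\bmod\mathcal K$ has some period $N'$. Adding $N'y$ to one variable changes $v\bmod\mathcal K$ by an amount that is additive in $y$ and ranges over a finite set. This amount is torsion, so $v$ is periodic.
\end{proof}

\subsection{Removing one term from the type}

\begin{proposition}\label{remove}
Assume Theorem \ref{structure} for fewer than $|S|$ variables. Let $\cJ$ be a downward closed family of proper subsets of $S$, and let $J\in\cJ$ be maximal. Suppose that $\delta\Phi$ has type $\cJ$ in every direction. Then there are a null function $a'$ and a short sum of monomials $\Theta$ such that $\delta(\Phi-a'-\Theta)$ has type $\cJ\setminus\{J\}$ in every direction.
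\end{proposition}

\begin{proof}
Put $I:=S\setminus J$, and write points as $(y,z)\in G^I\times G^J$. Let $\cN$ be the family of subsets of $S$ that do not contain $J$. Then $\cJ\setminus\{J\}\subset\cN$.

\emph{Step 1: tame slices.} We find tame functions $\Lambda(y)$ on $G^J$, and $a(y,z)\in W(z)$, such that
\begin{equation}\label{slices}
\Phi(y,z)-\Lambda(y)(z)-a(y,z)\quad\text{has type }\cN.
\end{equation}
This is trivial if $J=\emptyset$. Otherwise call a grid $\gamma$ in $G^J$ \emph{good for $y$} if the inclusion defining type $\cJ$ holds on all its lines in the slice at $y$. Each line $\ell$ then has a \emph{label}, namely the summand indexed by $J$. The label lies in a set $W(\ell)$ that does not depend on $y$. Call $z$ \emph{typical for $y$} if almost all grids with $x^0=z$ are good for $y$.

For almost all $y$, at least half of the grids are good for $y$ and have $x^0$ typical for $y$. These grids, with their labels, form a dense subset $E_y$ of the set of all labelled grids. By Lemma \ref{pack}(ii), $E_y$ meets $E_{y_0}$ densely for some $y_0$ in a fixed small set. On the intersection the labels cancel. Lemma \ref{grid} therefore gives a tame $\Lambda(y)$ such that
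$$\phi:=\Phi(y,\cdot)-\Phi(y_0,\cdot)-\Lambda(y)$$
agrees with a null function on a dense set $E$ of points typical for both $y$ and $y_0$.

By typicality, for almost all $z$ there is a dense set of $z^*$ such that $z-z^*\in E$ and the grid with $x^0=z-z^*$, $x^1=z^*$ is good for $y$ and $y_0$. By random sampling, one small set contains such a $z^*$ for almost all $(y,z)$. Now $\phi(z)$ is $\sum_{\tau\in\{0,1\}^J}\phi(x^\tau)$ plus $O(1)$ defects of lines of this grid. Given $y$ and $z^*$, each of these terms is null in $z$, apart from the labels. Let $a(y,z)$ be $\Phi(y_0,z)$ plus the contribution of the labels. Set $\Lambda$ and $a$ to zero in the exceptional cases. This proves \eqref{slices}.

\emph{Step 2: defects in the $I$ variables.} For almost every line $\ell$ of $G^I$, the tame function $\delta\Lambda(\ell)$ satisfies
$$\delta\Lambda(\ell)(z)\in w_\ell(z)+\sum_{j\in J}W(\ell,z_{J\setminus j}),\qquad w_\ell(z)\in W(z),$$
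for at least half of the $z$. Apply Lemma \ref{pack}(ii) to the graphs of the partial functions $w_\ell$, and then Lemma \ref{basic}(ii). We find that $\delta\Lambda$ is a.e. near a small set of tame functions, in the null norm.

Lemma \ref{short} now gives a map $\Lambda'$ with tame values, such that $\Lambda'-\Lambda$ is a.e. near a small set. After adjusting $a$, \eqref{slices} holds for $\Lambda'$. Moreover, for every line $\ell$, the function $\delta\Lambda'(\ell)$ is within a short distance $\rho$ of $c(\ell)\cdot\psi$. Here $\psi=(\psi_1,\dots,\psi_r)$ is a short list of tame functions, and $c(\ell)\in[-R,R]^r$ with $R$ short.

Let $\mathcal K$ be generated by the $m\in[-6R,6R]^r$ for which $m\cdot\psi$ has null norm at most $6\rho$. Then $c$ is a cocycle modulo $\mathcal K$. A maximal independent set of these vectors generates a subgroup of index at most $(6Rr)^r$ in $\mathcal K$. Hence a short list of them generates $\mathcal K$, and $m\cdot\psi$ is null, uniformly for $m\in\mathcal K$.

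Take $\beta,v$ from Lemma \ref{cocycle}, and put $a':=a+v(y)\cdot\psi(z)\in W(z)$. This function is null, since $J\neq S$. In directions in $J$, the function $\delta(\Phi-a')$ has type $\cN$, by Lemma \ref{basic}(i). In directions in $I$ it equals $\delta\lfloor\beta\rfloor\cdot\psi$ plus a function of type $\cN$.

\emph{Step 3: brackets.} By hypothesis each $\psi_l$ is null plus a short sum of monomials $[\beta_1',\dots,\beta_t']T$. Let $\Theta$ be the sum, over $l$ and these monomials, of $[\beta_l(y),\beta_1',\dots,\beta_t']T$. By \eqref{carry}, $\delta\Theta$ equals $\delta\lfloor\beta\rfloor\cdot\psi$ in directions in $I$, and $0$ in directions in $J$, up to an error in $\sum_{J'\subsetneq J}W(\ell_{J'})$. So in every direction $D:=\delta(\Phi-a'-\Theta)$ has both type $\cJ$ and type $\cN$.

\emph{Step 4: intersecting the types.} Write the space of lines in a given direction as a product with coordinates $(y,z)$. Write $D=D_0+D_1$, where $D_0(y,z)\in W(z)$ and $D_1$ has type $\cJ\setminus\{J\}$. Then $D_0$ has type $\cN$, so a.e.
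\begin{equation}\label{inter}
D_0(y,z)\in\sum_{j\in J}W(y,z_{J\setminus j}).
\end{equation}
For almost all $(y,z)$, there is a dense set of $y'$ such that $D_0(y',z)=D_0(y,z)$ and \eqref{inter} holds at $(y',z)$. By sampling, one small set contains such a $y'$ for almost all $(y,z)$. Hence $D_0\in\sum_{j\in J}W(z_{J\setminus j})$ a.e., as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Induct on $|S|$. By Lemma \ref{basic}(i) we can start with $\cJ$ the family of all proper subsets of $S$. Apply Proposition \ref{remove} until $\cJ$ is empty. The function that remains is additive on almost all lines. By Lemma \ref{short}(i), with $W=\{0\}$ and the norm that is infinite off $0$, it agrees a.e. with a multilinear map. So $\Phi$ minus a short sum of monomials agrees a.e. with a null function. This difference is tame, so it is null by Lemma \ref{basic}(ii).
\end{proof}

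\section{Reduction to bounded period}

\subsection{Nilsequences}

Arrange $0,1,\dots,N$ in a tree with root $0$, where $N$ is short, and let $t^-$ be the parent of $t$. Take weights as in Definition \ref{tri} with $w_t>w_{t^-}$, and polynomials $\beta_t\colon V\to\Q$ of degree at most $w_t-w_{t^-}$. Let $\varphi$ be a function on $\{1\}\times\R^N$, supported where all coordinates are $O(1)$, with Lipschitz constant $\exp(L^{O(1)})$. Put
$$g(x):=1-\sum_t\beta_t(x)E_{t,t^-},\qquad F(g\Gamma_w):=\sum_{m\in\{1\}\times\Z^N}\varphi(gm).$$
From now on a \emph{nilsequence} is a function $\chi(x)=F(g(x)\Gamma_w)$ of this form with $|F|\leq1$.

Such functions are admissible in Theorem \ref{main}. At most $O(1)^N$ terms of the sum are nonzero, so $F$ has Lipschitz constant $\exp(L^{O(1)})$. The map $g$ is the product of the polynomial maps $1-\beta_tE_{t,t^-}$, with parents to the left of their children. It is therefore polynomial, by the Lazard--Leibman theorem \cite[Corollary B.4]{gtz}. The entries of $g(x)^{-1}g(x+y)-1$ are rational polynomials vanishing at $y=0$, so $g(x)\Gamma_w$ is periodic.

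Nilsequences are closed under translation and conjugation. They are closed under bounded products, by joining trees at the root. Choose a Lipschitz $\varpi\geq0$ of bounded support with $\sum_{m\in\Z}\varpi(u+m)=1$. For a leaf $t$, summing the factor $\varpi(u_t)e(-u_t)$ over $m_t$ produces $e(m_{t^-}\beta_t)$. In particular rational polynomial phases of degree at most $s$ are nilsequences.

Suppose that $x=y_1+\dots+y_k$. Expand $\beta_t(x)=\sum_i\beta_{t,i}$ into $O(1)$ terms, each involving at most $w_t-w_{t^-}$ of the $y$'s. For a descending path $a,t_1,\dots,t_r=t$ put
\begin{equation}\label{lift}
\gamma_{ta}:=\sum_{i_1,\dots,i_r}[\beta_{t_1,i_1},\dots,\beta_{t_r,i_r}].
\end{equation}
This defines $\gamma\in\Gamma_w$. For $r\geq1$, the entry $(g(x)\gamma)_{ta}=\gamma_{ta}-\beta_t\gamma_{t^-a}$ is minus the sum of the fractional parts discarded by the outermost brackets in \eqref{lift}. Each of these involves at most $w_t-w_a$ of the $y$'s.

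\begin{lemma}[Nilsequences are obstructions]\label{cells}
Let $\chi$ be a nilsequence and let $f$ be $1$-bounded. If $\|f\overline\chi\|_{U^{s+1}}$ is large, then so is $\|f\|_{U^{s+1}}$. This applies in particular when $|\E f\overline\chi|$ is large.
\end{lemma}

\begin{proof}
Take $k=s+1$, and specify all the fractional parts above to high accuracy. This gives a small partition into cylinder sets, on each of which $\chi(y_1+\dots+y_{s+1})$ varies by less than any prescribed large quantity. So $f(y_1+\dots+y_{s+1})$ is biased.
\end{proof}

\subsection{Bracket phases}

A \emph{bracket phase} is a function $M(x_1,\dots,x_d)=\Theta(x_1,\dots,x_{d-1})\cdot x_d$, where $\Theta$ is a short sum of monomials with values in a finite subgroup of $(\Q/\Z)^n$. Let $M^\sigma$ denote $M$ with its variables permuted by $\sigma$. Changing $\Theta$ by a null function changes $M$ by a cylindrical function. By Lemma \ref{basic}, for $m=O(1)$ and every $i$,
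\begin{equation}\label{dilate}
M(\dots,a+mx_i,\dots)-mM\quad\text{is cylindrical.}
\end{equation}
For bounded signed sums of permuted bracket phases, write $M\sim M'$ if $e(M-M')$ is biased. By (B1), (B3) and \eqref{dilate}, such relations can be added. For the same reason, if $Fe(-M)$ is biased and $M\sim M'$, then $Fe(-M')$ is biased.

\begin{proposition}[Finding a bracket phase]\label{symbol}
Let $d\geq2$, and suppose that $f(Qx_1+x_2+\dots+x_{d+1})$ is biased. Then $f(Qx_1+x_2+\dots+x_d)e(-M)$ is biased for some bracket phase $M$. If $f$ has period $O(1)$, then $M$ can be taken multilinear, with denominators $O(1)$.
\end{proposition}

\begin{proof}
Let $f$ be defined on $G=(\Z/N\Z)^n$. For $h\in G^{d-1}$ put $f_h:=\Delta_{Qh_1}\Delta_{h_2}\cdots\Delta_{h_{d-1}}f$. Then $\E_h\|f_h\|_{U^2}^4$ is large. So for $h$ in a dense set $A$, the function $f_h$ has a large Fourier coefficient at some $\phi(h)\in\hat G$.

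Fix all coordinates of $h$ but one, and let $B$ be a dense set of values of that coordinate for which $h\in A$. We recall Gowers's argument that $\phi$ respects a dense set of additive quadruples in $B$. With $q\in\{1,Q\}$, a $1$-bounded $f'$ and suitable phases $\theta$, the average
$$\E_{x,a,b}f'(x+qb)\overline{f'(x+qa)}\,1_B(b-a)\,e\big(\theta(b-a)-\phi(b-a)\cdot(x+qa)\big)$$
is large. Apply Cauchy--Schwarz in $a$ and in $b$. Averaging in $x$ then leaves only the respected quadruples.

Fix one member of the quadruples, and apply Proposition \ref{freiman}(i) with the norm that is infinite off $0$. Do this in each direction in turn. We obtain a dense $A'\subset A$ and functions $T_i$ such that $\phi-T_i$ on $A'$, and $\delta T_i$ on all $i$-lines, lie in small sets that do not depend on the $i$th coordinate.

By H\"older's inequality there are shifts $y_i^0,y_i^1,y_i^2$ such that a dense set of grids have $x^\tau+y^\tau\in A'$ for all $\tau$. Lemma \ref{grid} applies to the functions $\phi(\cdot+y^\tau)$. Together with Theorem \ref{structure} and Lemma \ref{basic}(i), it shows that $\phi=\Theta+\nu$ on a dense subset of $A$, with $\Theta$ a short sum of monomials and $\nu$ null.

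Now $f_h(x)$ is $f(Qh_1+h_2+\dots+h_{d-1}+x)$ times a cylinder function, so the first claim follows from (B3). If $\hat G$ has exponent $O(1)$, then every monomial with $r\geq1$ is null. This gives the second claim.
\end{proof}

The next lemma is the symmetry argument of \cite{gt}.

\begin{lemma}[Symmetry]\label{symmetry}
If $M$ is a bracket phase and $f(x_1+\dots+x_d)e(-M)$ is biased, then $M\sim M^\sigma$ for all $\sigma$.
\end{lemma}

\begin{proof}
It suffices to treat the transposition of $x=x_i$ with $y=x_d$. We suppress the other variables. Apply Cauchy--Schwarz to duplicate $x$, which removes the factor omitting $x$. Substitute $y=z-x-x'$ and fix a suitable $z$. Each factor other than the phase now omits one of the variables. Since $M$ is linear in $y$, the phase is $M(x,x')-M(x',x)$ plus terms omitting $x$ or $x'$.
\end{proof}

\begin{lemma}[Integration]\label{integrate}
Let $M$ be a bracket phase in $2\leq d\leq s$ variables, and put $y:=(Qx_1,x_2,\dots,x_d)$. If $F(x)e(-\sum_\sigma M^\sigma(y))$ is biased, then so is $F(x)\overline\chi(y_1+\dots+y_d)$ for some nilsequence $\chi$.
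\end{lemma}

\begin{proof}
Write $M$ as a short sum of terms $[\beta_1,\dots,\beta_r]\beta_{r+1}\bmod1$, with all $\beta_t$ rational multilinear forms. For each term attach a path of $r+1$ nodes to the root, carrying the polynomials $\beta_t(x,\dots,x)$. Expand these multilinearly at $y_1+\dots+y_d$, and let $m_t:=\gamma_{t0}$ be as in \eqref{lift}.

The fractional parts attached to nodes other than leaves involve at most $d-1$ variables. By pigeonholing, the given bias persists on a cylinder set where each of the corresponding coordinates $(gm)_t$ is within $1/10$ of a constant $u_t^*$. Let $\varphi$ be the product of the leaf factors $\varpi(u_t)e(-u_t)$ and, for the other nodes, cutoffs equal to $1$ within $1/10$ of $u_t^*$ and supported within $1/4$ of it.

At most one choice of the non-leaf coordinates of $m$ contributes to the sum, so $|F|\leq1$ on the nilmanifold. On our cylinder set
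$$\chi(y_1+\dots+y_d)=e\Big(\sum_{i_1,\dots,i_d}M(y_{i_1},\dots,y_{i_d})\Big).$$
The terms that do not come from permutations omit a variable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduce}]
Suppose that $f(Qx_1+x_2+\dots+x_{d+1})$ is biased, with $2\leq d\leq s$ and $Q=O(1)$. Put $m:=d!Q^{d-1}$ and $Q':=mQ$. We claim that $(f\overline\chi)(Q'x_1+x_2+\dots+x_d)$ is biased for some nilsequence $\chi$.

Take $M$ from Proposition \ref{symbol}, and put $M':=Q^{d-1}M$. Replace $x_i$ by $a_i+Qx_i$ for $i\geq2$. By (B2) and \eqref{dilate}, $f(a+Q\sum x_i)e(-M')$ is biased for some $a$. So $M'\sim M'^\sigma$ by Lemma \ref{symmetry}.

Lift the outermost coefficients of $M'$ to $\Q$ and divide them by $Q'$. This gives a bracket phase $M''$ with $Q'M''=M'$. By \eqref{dilate}, $\sum_\sigma M''^\sigma(Q'x_1,x_2,\dots,x_d)$ differs by a cylindrical function from
$$\sum_\sigma M'^\sigma\sim d!M'=mM.$$
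On the other hand, replacing $x_1$ by $a_1+mx_1$ shows that $f(Q'x_1+x_2+\dots+x_d)e(-mM)$ is biased. The claim follows from Lemma \ref{integrate}.

Start from $d=s$, $Q=1$ and iterate. We reach a nilsequence $\chi$ and $Q=O(1)$ such that $f':=f\overline\chi$ has $f'(Qx_1+x_2)$ biased. The fourth power of the box norm is $\sum_\zeta(\sum_{Q\xi=\zeta}|\hat f'(\xi)|^2)^2$. So the inner sum is large for some $\zeta=Q\xi_0$, and $\chi(x)e(\xi_0\cdot x)$ is the required nilsequence.
\end{proof}

\section{Models for systems of polynomials}\label{models}

In Sections \ref{models}--\ref{bounded-sec}, group-valued functions have period $O(1)$ and take values in groups of exponent $O(1)$. The exceptions are integer-valued polynomials, which are used only modulo some $O(1)$.

\subsection{Weighted lattices}

A \emph{weighted lattice} is a group $\sF=\Z^D$ whose coordinates have weights $1\leq w_b=O(1)$. On $V$ all weights are $1$. We give $\binom x\alpha$ the degree $\sum\alpha_bw_b$. A \emph{polynomial map} into $\sF$ has $b$th coordinate of degree at most $w_b$.

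A \emph{$t$-cube} is a map $c(\omega)=\sum_Ia_I\prod_{i\in I}\omega_i$ on $\{0,1\}^t$, where $a_I$ is supported on the coordinates of weight at least $|I|$. Cubes form a group and are preserved by polynomial maps. For an $e$-cube $c$ put $d^e\kappa(c):=\sum_\omega(-1)^{e-|\omega|}\kappa(c(\omega))$.

\begin{lemma}[Testing]\label{test}\
\begin{itemize}
\item[(i)] A polynomial of degree $O(1)$ that vanishes a.e. vanishes identically.
\item[(ii)] A function $\kappa$ is a polynomial of degree less than $e$ if and only if $d^e\kappa=0$.
\item[(iii)] If $d^e\kappa=0$ a.e., then $\kappa$ agrees a.e. with a polynomial of degree less than $e$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By differentiation and induction, a nonzero polynomial of degree $d$ is nonzero with probability at least $2^{-d}$.

(ii) One direction is clear. For the other, take basis vectors $\tau_i$ of total weight at least $e$. Choose faces $\Phi_i$, of codimension at most the weight of $\tau_i$, that meet only in $(1,\dots,1)$. Differencing $d^e\kappa$ along the cubes $\tau_i1_{\Phi_i}$ gives $\prod_i\partial_{\tau_i}\kappa=0$, where $\partial_\tau\kappa(x):=\kappa(x+\tau)-\kappa(x)$.

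(iii) The same differencing shows that $\partial_{h_1}\cdots\partial_{h_e}\kappa(x)=0$ for almost all $x,h$. We use the standard correction of \cite{akklr}. For fixed $x$, consider $-\sum_{\omega\neq0}(-1)^{|\omega|}\kappa(x+\omega\cdot h)$. Resampling one $h_i$ changes this by a uniformly random $e$th derivative. So it equals a constant $P(x)$ for almost all $h$, and $P=\kappa$ a.e.

Evaluate $P(x+\omega'\cdot a)$ using the directions $h_i+\omega'\cdot b_i$, with $h_i,b_i$ random. This writes $\partial_{a_1}\cdots\partial_{a_e}P(x)$ as a signed sum of uniformly random $e$th derivatives of $\kappa$, so it vanishes. Thus $P$ is a polynomial, and (i) and (ii) bound its degree.
\end{proof}

The next lemma is an almost everywhere version of \cite[Theorem 4.1]{cgs-free}. Its proof lifts translations, as in \cite{hk}.

\begin{lemma}[Splitting]\label{split}
Let $\sF$ have short dimension, and let $\rho$ be a function on its $e$-cubes. Suppose that a.e. $\rho$ is invariant under permutations of the coordinates, changes sign under reflections, and satisfies
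\begin{equation}\label{concat}
\rho(c_0,c_2)=\rho(c_0,c_1)+\rho(c_1,c_2).
\end{equation}
Here $(c_0,c_1)$ and $(c_1,c_2)$ are $e$-cubes with a common facet. Then $\rho=d^e\Psi$ a.e. for some $\Psi$.
\end{lemma}

\begin{proof}
Induct on $e$, the case $e=0$ being trivial. Let $\tau_b$ be the basis vectors, and put $j_b:=\min(w_b,e)$. Let $\Phi$ be the face $\omega_1=\dots=\omega_{j_b}=1$.

By \eqref{concat}, $\rho(c+\tau_b1_\Phi)-\rho(c)$ is a.e. unchanged when we add to $c$ a random cube supported on a facet $\omega_i=0$ with $i\leq j_b$. Every cube vanishing on $\Phi$ is a sum of one such cube for each $i$. So this difference is a.e. a function of $c|_\Phi$, and that function inherits the hypotheses. By induction and symmetry there is $\theta_b$ such that, for every face $\Phi$ of codimension $j_b$,
\begin{equation}\label{transl}
\rho(c+\tau_b1_\Phi)-\rho(c)=\sum_{\omega\in\Phi}(-1)^{e-|\omega|}\theta_b(c(\omega))\quad\text{a.e.}
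\end{equation}
Apply two such translations in both orders, on faces meeting in dimension $\max(e-j_b-j_{b'},0)$. By Lemma \ref{test}, $C_{bb'}:=\partial_{\tau_b}\theta_{b'}-\partial_{\tau_{b'}}\theta_b$ agrees a.e. with a polynomial of degree less than $e-j_b-j_{b'}$.

Choose a random base point. Let $\Psi(x)$ be the sum of the $\theta_b$ along the lattice path from it to $x$ that changes the coordinates in order. Then $\Psi$ has period $O(1)$. The difference $\partial_{\tau_b}\Psi(x)-\theta_b(x)$ is the sum, over $b'>b$, of $C_{bb'}$ along the $b'$th segment of the path. Within a period the path is short, and each of its points is uniformly random. So for some base point, every $\partial_{\tau_b}\Psi-\theta_b$ agrees a.e. with a polynomial of degree less than $e-j_b$.

By \eqref{transl}, $\rho-d^e\Psi$ is a.e. invariant under each $\tau_b1_\Phi$. Modulo the period, every cube is a short sum of these. Hence $\rho-d^e\Psi$ is a.e. constant, and the constant is zero by \eqref{concat}.
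\end{proof}

We also need the Bogdanov--Viola lemma \cite{bv}, with a weight and with pairwise independent samples.

\begin{lemma}[Bias implies determination]\label{bv}
Let $H$ be a finite abelian group, let $R\colon H\to\frac1Q\Z/\Z$, and let $|w|\leq1$ satisfy $|\E\,e(R)w|\geq\eps$. Choose $t=\lceil C\log(2Q/\eps)\rceil$ random elements of $H$, with $C$ a large constant. With probability at least $1/2$, for all but a proportion $\eps$ of $x$, the value $R(x)$ is a fixed function of the values $\partial_yR(x)$ and $w(x+y)$, where $y$ ranges over the subset sums of these elements.
\end{lemma}

\begin{proof}
The nonempty subset sums are pairwise independent. So the average $e(R(x))\E_ye(\partial_yR(x))w(x+y)$ differs from $\E\,e(R)w$ by at most $(2^t-1)^{-1/2}$ in mean square. When it differs by less than $\eps/Q$, the second factor determines $R(x)$.
\end{proof}

\subsection{Construction of the model}

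We must keep track of dependence on a parameter $z$, which ranges over a dense periodic subset $\Omega$ of some $\Z^{n'}$. A \emph{family} is a polynomial in $(x,z)$ of total degree $O(1)$. Its \emph{degree} will mean its degree in $x$. Assertions about families are made for each $z\in\Omega$, and to \emph{shrink} $\Omega$ is to pass to a dense subset. Taking $n'=0$ gives statements about single polynomials.

\begin{definition}[Systems]
A \emph{system} of degree $d$ is a tuple $u=(u_1,\dots,u_d)$, where $u_j$ is a short list of $\Z/Q\Z$-valued families of degree at most $j$. We call $j$ the \emph{level}. To \emph{enlarge} $u$ is to adjoin derivatives $\partial_{y_1}\cdots\partial_{y_i}u_j$ at level $j-i$, with the $y$'s independent of $z$.
\end{definition}

After enlarging by all derivatives in $t$ given directions, every translate of the original system by an element of their span is a function of the new system. This adds $t^{O(1)}$ members at lower levels for each original member.

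\begin{proposition}[Models]\label{model}
Let $u$ be a system of degree $d$ on $V$, let $\mathcal L_1,\dots,\mathcal L_r\colon V'\to V$ be homomorphisms of lattices with $r=O(1)$, and let $d<T=O(1)$. After enlarging $u$ and shrinking $\Omega$, the following holds for the system $v:=(u\circ\mathcal L_i)_i$, whose $j$th level takes values in a group $A_j$.

There are weighted lattices $\sF,\sF'$ of short dimension with weights at most $d$, a map $\pi\colon\sF\to\prod_jA_j$ with $\pi_j$ a polynomial of degree at most $j$, and a family of polynomial maps $q\colon V'\times\sF'\to\sF$ with $\pi(q(x,x'))=v(x)$. Call a value of $v$ on a point or a cube \emph{realised}.
\begin{itemize}
\item[(a)] For every $T$-cube $c$ in $V'$ and a random cube $c'$ in $\sF'$, the cube $q(c,c')$ is uniform among the cubes that $\pi$ maps to $v(c)$. If $c$ is also random, the law of $q(c,c')$ is within $e^{-c_0L}$ of uniform in total variation, for a constant $c_0>0$.
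\item[(b)] Let $e<T$, and suppose that $d^e\kappa(c)$ is a.e. a function of $v(c)$. Then $\kappa=P+\Psi(q)$ a.e. on $V'\times\sF'$, where $P$ has degree less than $e$. If $\kappa$ is a polynomial of degree at most $d'$, with $e-1\leq d'<T$, then $\Psi$ can be taken to be a polynomial of degree at most $d'$, and the identity holds everywhere.
\item[(c)] Let $\phi$ map a weighted lattice $\mathsf E$ to $\prod_jA_j$, with $\phi_j$ of degree at most $j$. Suppose that $\phi$ sends almost all $T$-cubes to realised cubes. Then there is a polynomial map $\tilde\phi\colon\mathsf E\times\sF'\to\sF$ with $\tilde\phi(x,\sF')=\pi^{-1}(\phi(x))$ for all $x$.
\item[(d)] A polynomial of degree $O(1)$ on $\sF$ that is constant on each realised fibre of $\pi$ is constant on each fibre. The fibres of $\pi_{\leq j}(\sF)\to\pi_{<j}(\sF)$ are cosets of one subgroup of $A_j$.
\end{itemize}
\end{proposition}

\begin{proof}
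\emph{Step 1: (a) implies (b).} Write $d^e\kappa=\rho(v(c))$ a.e. The identities of Lemma \ref{split} are conditions on $(e+1)$-cubes, so by (a) they hold a.e. for $\rho\circ\pi$. Thus $\rho\circ\pi=d^e\Psi$ a.e. Using (a) again, $d^e(\kappa-\Psi(q))=0$ a.e., and Lemma \ref{test}(iii) gives $P$. In the polynomial case, (a) shows that $d^{d'+1}\Psi=0$ a.e. We correct $\Psi$ by Lemma \ref{test}(iii) and conclude by Lemma \ref{test}(i).

\emph{Step 2: regularisation.} For each level $j$ we maintain subgroups $N_0=N_1\subset\dots\subset N_{j+1}=\hat A_j$ such that
\begin{equation}\label{determined}
(\xi\cdot d^ev_j(c))_{\xi\in N_e}\quad\text{is a.e. a function of }v_{<j}(c).
\end{equation}
We put $N_e=\hat A_j$ for all $e>j$, and initially $N_e=0$ for $e\leq j$. Below we choose short numbers $\bar D_j$ that bound the length of level $j$ throughout. Put $\eps_j:=\exp(-L-C\bar D_j)$, with $C$ a large constant.

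On a $T$-cube $c=(x+\omega\cdot h)_\omega$, every character of $v_j(c)$ has the form
$$R(c)=\sum_I\xi_I\cdot\Big(\prod_{i\in I}\partial_{h_i}\Big)v_j(x).$$
Call $I$ \emph{new} if $\xi_I\notin N_{|I|}$. Suppose that some $I$ is new, and that $e(R)$ has correlation at least $\eps_j$ with a $1$-bounded function of $v_{<j}(c)$. Apply Lemma \ref{bv} on the group of cubes. After enlarging $u_{\leq j}$ in $O(L+\bar D_j)$ directions, $R$ is a function of $v_{<j}(c)$ outside a set of density $\eps_j$.

Subtract the terms that are not new, and choose a maximal new $I$. Difference between two random values $h_i,h_i'$ for each $i\in I$. Only $\xi_I\cdot d^{|I|}v_j(c^*)$ survives, where $c^*$ has base point $x+\sum_{i\in I}h_i$ and directions $h_i'-h_i$. Fix typical $h_1,\dots,h_T$. Then $c^*$ is a random cube, and all points involved are fixed translates of its vertices. So after enlarging $u_{<j}$ in these $T$ directions, we can add $\xi_I$ to $N_e$ for all $e\geq|I|$. If $|I|=1$, fixing one vertex shows that we can also add it to $N_0$.

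There are $O(\bar D_j)$ steps at level $j$. Each multiplies the total exceptional density in \eqref{determined} by $O(1)$ and adds $O(\eps_j)$, so that density stays below $e^{-L}$. Each adds at most $(L+\bar D_{i+1}+\dots+\bar D_j)^{O(1)}$ members to level $i<j$, and none to other levels. So the $\bar D_j$ can be chosen short by downward recursion, and the process stops after a short number of steps.

With a parameter, we take a step whenever one is available for at least half of $\Omega$. We shrink $\Omega$ so that $j$, the $\xi_I$ and the random directions are common to all $z$. Each step costs a factor $\exp(-L^{O(1)})$ in density. At the end we keep those $z$ for which no step is available.

Put $K_e:=N_e^\perp\leq A_j$. Let $\mathcal C_j$ be the group of maps $\sum_Ia_I\prod_{i\in I}\omega_i$ with $a_I\in K_{|I|}$. The characters with no new $I$ are exactly those that annihilate $\mathcal C_j$. By Fourier inversion, the law of $(v_{<j}(c),v_j(c))$ is within $e^{-L}$ of a law invariant under $\mathcal C_j$.

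\emph{Step 3: adding a level.} Suppose that (a) and (c) have been achieved for $v_{<j}$, with a map $q$. By \eqref{determined} and (b), for each $e\leq j$ there is a polynomial $\Psi_e$ of degree at most $j$, with values in $A_j/K_e$, such that $v_j-\Psi_e(q)$ has degree less than $e$. For $e'>e$, property (a) and Lemma \ref{test} show that $\Psi_e-\Psi_{e'}$ has degree less than $e'$ modulo $K_e$.

Let $\Psi$ be an $A_j$-valued polynomial of degree at most $j$ whose coefficients of degree $e$ lift those of $\Psi_e$. There is a small number of possibilities, so we may take $\Psi$ independent of $z$. Then $P:=v_j-\Psi(q)$ has its coefficients of degree $e$ in $K_e$. In particular $P$ maps cubes into $\mathcal C_j$.

Adjoin to $\sF$ a lattice $\sF_j=\bigoplus_{e=1}^j\Z^{r_e}$, where $\Z^{r_e}$ has weight $e$ and short rank. Choose a homomorphism $\lambda\colon\sF_j\to A_j$ mapping $\Z^{r_e}$ onto $K_e$, and put $\pi_j:=\Psi+\lambda$. Lift each coefficient of $P$ of degree $e$ to $\Z^{r_{\max(e,1)}}$. This gives a polynomial map $\tilde P$ into $\sF_j$.

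The lift can be taken to be a family. Indeed, by Smith normal form, $K_e$ is a sum of subgroups of cyclic summands of $A_j$ of prime power order. Every function between cyclic $p$-groups of order $O(1)$ is a polynomial of degree $O(1)$. So a right inverse of $(\Z/Q\Z)^{r_e}\to K_e$ extends to a polynomial of degree $O(1)$ on $A_j$. Apply it to the coefficients of $P$, and lift the resulting polynomials in $z$ to $\Z$.

For each $e$, adjoin to $\sF'$ a copy of $\ker\lambda\cap\bigoplus_{e'\geq e}\Z^{r_{e'}}$ with weight $e$. Let $\iota$ be the sum of the inclusions into $\sF_j$, and put $q_j:=\tilde P+\iota$. Now $\lambda$ maps the cubes of $\sF_j$ onto $\mathcal C_j$, and $\iota$ maps cubes onto the kernel. Hence $q_j$ is uniform on the cubes lying above $P(c,c')$. This gives the first half of (a).

The old cube $q(c,c')$ is independent of $v_j(c)$ given $v_{<j}(c)$. By Step 2, $P(c,c')$ is therefore nearly uniform on $\mathcal C_j$ and nearly independent of that cube. This gives the second half of (a).

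For (c), suppose that $\tilde\phi$ has been constructed below level $j$. On realised cubes, the first half of (a) shows that $\phi_j-\Psi(\tilde\phi)$ lies in $\mathcal C_j$. By Lemma \ref{test}, its coefficients of degree $e$ lie in $K_e$. We lift it and add $\iota$, exactly as before.

\emph{Step 4: proof of (d).} By (a), we can apply (c) to $\phi=\pi$. If $\Xi$ is constant on each realised fibre, then the polynomial $\Xi(\tilde\pi(x,x'))-\Xi(x)$ vanishes a.e., hence everywhere. This is the first assertion. Apply it, in the model for $v_{<j}$, to $\Psi\bmod K_1$. This shows that the fibres in the second assertion are cosets of $K_1$.
\end{proof}

\begin{corollary}\label{descent}
Let $u$ be a system of degree $d$. For each $z\in\Omega$, suppose that $d^e\kappa_z(c)$ is a.e. a function of $u(c)$. After shrinking $\Omega$, the following hold.
\begin{itemize}
\item[(i)] There is a system $u'$ of degree $d$ such that $\kappa_z=P_z+\Psi_z(u')$ a.e., where $P_z$ has degree less than $e$. If $\kappa_z$ is a polynomial of degree $O(1)$, the identity holds everywhere.
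\item[(ii)] If $e=0$ and each $\kappa_z$ is a polynomial of degree $O(1)$, then $\kappa_z$ is given by a family.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Proposition \ref{model}(b) and fix a typical $x'$. Modulo the period there is a small number of choices for $x'$. In case (ii) there is also a small number of choices for the polynomial $\Psi$. Pigeonhole.
\end{proof}

\section{Integrating an approximate cocycle}

The goal of this section is a twisted $U^2$ inverse theorem that depends polynomially on the parameter.

\begin{proposition}[Twisted $U^2$ inverse theorem]\label{twisted}
Let $B\colon V^2\to\frac1Q\Z/\Z$ be a family. For each $z\in\Omega$, let $f_z$ be a $1$-bounded periodic function such that $f_z(x+y)e(-B(x,y))$ is biased. After shrinking $\Omega$, there is a family $P$ such that $\|f_ze(-P)\|_{U^2}$ is large for all $z\in\Omega$.
\end{proposition}

Subtracting functions of one variable, we may assume that $B(x,0)=B(0,y)=0$. Let $B$ have degree at most $d$, with $d\geq2$. A \emph{$2$-cocycle} is a function satisfying $c(x,y)+c(x+y,w)=c(x,y+w)+c(y,w)$.

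\begin{lemma}[Making the cocycle exact]\label{hurewicz}
After shrinking $\Omega$, there are a system $u$ of degree $d-1$ on $V^2$, dense subgroups $H_z\leq V$ and functions $\psi_z$ such that $B-\psi_z(u)$ is a $2$-cocycle on $H_z$. The values of $\psi_z$ have denominators $O(1)$, and the coset $x+H_z$ is a function of a system on $V$.
\end{lemma}

\begin{proof}
For $a\in V^{\{0,\dots,5\}}$ and arbitrary indices $i,j,k$, put $[ijk]:=(a_j-a_i,a_k-a_j)$. By hypothesis $e(B[024])$ is a biased function of $a_0,a_2,a_4$. Hence $\E\,e(R)$ is large, where
$$R(a):=\sum_{i\in\{0,1\}}\ \sum_{j\in\{2,3\}}\ \sum_{k\in\{4,5\}}(-1)^{i+j+k}B[ijk].$$
By Lemma \ref{bv} there is a system $u$ of derivatives of $B$ such that $R$ is a.e. a function of the \emph{pattern} $v(a):=(u[ijk])_{i,j,k}$. Apply Proposition \ref{model} to the maps $[ijk]$, with $T>d$. Now fix $z$, and put $X_5:=\pi(\sF)$.

By (b) with $e=0$, we have $R=\Xi(q)$ for a polynomial $\Xi$. By (a) and (d), $\Xi=\bar\Xi\circ\pi$ for a function $\bar\Xi$ on $X_5$.

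A map $\sigma$ from $\{0,\dots,5\}$ to itself acts on patterns by reindexing, and $\sigma^*v(a)=v(a\circ\sigma)$. Apply (c) to $\sigma^*\pi$. We find that $\sigma^*X_5\subset X_5$, and that $\bar\Xi\circ\sigma^*\circ\pi$ is a polynomial of degree at most $d$.

For $k\leq5$, let $X_k$ be the set of restrictions of elements of $X_5$ to the indices $0,\dots,k$. Then $X$ is a simplicial set, truncated in dimension $5$. It has one vertex, by Lemma \ref{test}(i). Define a $3$-cochain $D$ on $X$ by reindexing along $(0,1,1,2,2,3)$ and applying $\bar\Xi$. On a realised pattern, our normalisation of $B$ gives
\begin{equation}\label{tetra}
D=B[012]-B[013]+B[023]-B[123].
\end{equation}
The coboundary of $D$, pulled back to $\sF$, is a polynomial that vanishes above realised patterns. By Lemma \ref{test}(i), $D$ is a cocycle.

Next, every horn in $X$ of dimension at most $5$ can be filled. Let $X^{\leq j}$ be the image of $X$ in the first $j$ levels. By (d), the fibres of $X_5^{\leq j}\to X_5^{<j}$ are cosets of a group $K^j$. Reindexing is linear and preserves fibres, so it preserves $K^j$. Each $X_k$ is a retract of $X_5$. Thus $X^{\leq j}\to X^{<j}$ is a principal bundle for a truncated simplicial abelian group $K^j_\bullet$.

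To fill a horn, fill its image in $X^{<j}$, lift the filler arbitrarily, and correct the lift by filling a horn in $K^j_\bullet$. The last step is Moore's theorem \cite[Theorem 17.1]{may}, whose proof uses no simplices of higher dimension. By repeatedly adjoining fillers for horns of dimension at least $6$, we extend $X$ to a Kan complex with the same $4$-skeleton.

A $3$-simplex of $X$ is determined by its faces, because each coordinate of a pattern involves only three indices. In a Kan complex every homotopy class is represented by a single simplex with degenerate boundary. Therefore
$$\pi_3(X)=0.$$
The exact sequences $\pi_2(K^j_\bullet)\to\pi_2(X^{\leq j})\to\pi_2(X^{<j})$ involve only simplices of dimension at most $4$. They show that $\pi_2(X)$ is annihilated by $Q^d$.

Let $\tilde X$ be the universal cover. For a simply connected space, the Hurewicz theorem says that $\pi_2\to H_2$ is an isomorphism and $\pi_3\to H_3$ is onto. So $H_3(\tilde X)=0$, and $H^3(\tilde X;A)=\operatorname{Ext}(\pi_2(X),A)$ for every $A$. The inclusion $\frac1Q\Z/\Z\subset Q^{-d-1}\Z/\Z$ induces zero on this group. Hence $D$ is the coboundary on $\tilde X$ of a cochain $\psi$ with values in $Q^{-d-1}\Z/\Z$.

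Sending $x\in V$ to the class of the edge with vertices $0,x$ gives a homomorphism $V\to\pi_1(X)$. It depends only on the pattern of that edge, so its kernel $H_z$ is dense. A simplex with vertices in $H_z$ has a unique lift to $\tilde X$ with all vertices at the base point, and this lift depends only on the pattern. So $\psi$ gives a function of the pattern of $(0,x,x+y)$ for $x,y\in H_z$. By \eqref{tetra}, subtracting it from $B$ gives a $2$-cocycle. We rename this pattern $u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twisted}]
We shrink $\Omega$ without further comment.

We begin with a retraction. Suppose that $H_z$ is a dense subgroup, and that $x+H_z$ is a function of a system. Write $V/H_z$ as a short sum of cyclic groups, whose orders are $O(1)$ and may be taken independent of $z$. By Corollary \ref{descent}(ii), the coordinate forms are families. Lift them to integer families $\ell_i$, linear in $x$. By averaging, there are $w_i\in V$, independent of $z$, that map to the standard generators. Then
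$$r(x):=x-\sum_i\ell_i(x)w_i$$
is a linear family with values in $H_z$. The difference $B(x,y)-B(rx,ry)$ is a function of a system of degree $d-1$. This system consists of the $\ell_i(x),\ell_i(y)$ modulo $O(1)$ and the derivatives of $B$ in the directions $w_i$.

Suppose first that $d=2$, so that $B$ is bilinear. By Lemma \ref{symmetry}, $B(x,y)-B(y,x)$ is biased, so its radical $H_z$ is dense. A short random list of values of $y$ determines $x+H_z$. With $r$ as above, $B(rx,ry)$ is symmetric, so it equals $\delta P$ for a quadratic family $P$. The remainder is a function of a short list of linear forms, and is therefore cylindrical. So $(f_ze(-P))(x+y)$ is biased, as required.

Now let $d\geq3$, and induct on $d$. Apply Lemma \ref{hurewicz}, and pull the cocycle back by $r$ to a $2$-cocycle $c$ on $V$. The commutator $c(x,y)-c(y,x)$ is an alternating bilinear form and a function of a system. By Corollary \ref{descent}(ii) it is a family. Let $\beta$ be its upper triangular part. Then $c-\beta$ is a symmetric cocycle on $\Z^n$, so it equals $\delta\kappa_z$ for some $\kappa_z$ of period $O(1)$. Thus, for a system $u'$ of degree $d-1$,
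\begin{equation}\label{decomp}
B=\delta\kappa_z+\beta+\Psi_z(u')\quad\text{on }V^2.
\end{equation}

By \eqref{decomp}, $\kappa_z(x_0+\dots+x_d)$ is cylindrical. So $\E\,e(d^{d+1}\kappa_z)$ is large. Apply Lemma \ref{bv}. For $w$ in the span of a short list, \eqref{decomp} shows that the derivatives $\partial_w\kappa_z$ are all functions of one system on $V$. Hence Corollary \ref{descent}(i) gives
$$\kappa_z=P_z+\Psi_z'(u'')\quad\text{a.e.},$$
where $P_z$ has degree at most $d$ and $u''$ is a system. We run this step with a power of $L$ in place of $L$, so that the exceptional density is much smaller than the bias in the hypothesis.

Now $\delta P_z$ is a polynomial and is a.e. a function of a system. By Corollary \ref{descent}(ii), it is a family. The coefficients of $P_z$ of degree at least $2$ occur among the coefficients of $\delta P_z$. So $P_z$ is a family plus an affine function.

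Insert these formulas into $f_z(x+y)e(-B)$. Expand $e(-\Psi_z(u'))$ and $e(-\Psi_z'(u''))$ in characters of the small groups in which $u'$ and $u''$ take values, and pigeonhole. We obtain a family $P'$, and a family $B'$ of degree at most $d-1$, such that $(f_ze(-P'))(x+y)e(-B')$ is biased. The induction hypothesis completes the proof.
\end{proof}

\section{The case of bounded period}\label{bounded-sec}

We prove Theorem \ref{bounded} by induction on $s$. The case $s=1$ is Fourier analysis, so let $s\geq2$. Say that $f$ has \emph{symbol} $M$ if $M$ is an $s$-linear form with denominators $O(1)$ and $f(v_1+\dots+v_s)e(-M(v))$ is biased. By Proposition \ref{symbol}, $f$ has a symbol $M$. By Lemma \ref{symmetry}, $M\sim M^\sigma$ for all $\sigma$.

For $1\leq j\leq s$, consider the following statement.
\begin{itemize}
\item[$(Y_j)$] For every composition $\lambda$ of $s$ into $j$ positive parts, there is a multilinear form $M_\lambda\sim M$, with denominators $O(1)$, that is invariant under $S_{\lambda_1}\times\dots\times S_{\lambda_j}$.
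\end{itemize}
The statement $(Y_s)$ is trivial.

\begin{lemma}\label{young}
Assume $(Y_j)$. If $f'$ has period $O(1)$ and symbol $M$, then $f'(x_1+\dots+x_j)e(-\rho)$ is biased for some polynomial $\rho$ on $V^j$ of degree at most $s$.
\end{lemma}

\begin{proof}
An invariant form $M_\lambda$ is obtained by differentiating a polynomial $P_\lambda$ exactly $\lambda_i$ times in $x_i$. Indeed, we can use its entries as the coefficients of the monomials $\binom x\alpha$ of multidegree $\lambda$. Put $P:=\sum_\lambda P_\lambda$. For $v_1,\dots,v_s\in V^j$ we have
$$\partial_{v_1}\cdots\partial_{v_s}P\sim\sum_{\iota}M(v_{1,\iota(1)},\dots,v_{s,\iota(s)}),$$
where $\iota$ ranges over the surjections $\{1,\dots,s\}\to\{1,\dots,j\}$.

For nonempty $\omega\subset\{1,\dots,j\}$, the function $f'(\sum_{i\in\omega}x_i)$ has as a symbol the corresponding sum over all $\iota$ with image in $\omega$. Let $\mathcal C$ denote complex conjugation. By inclusion--exclusion and (B1), there are shifts $a_\omega$ such that
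$$e(-P)\prod_{\omega\neq\emptyset}\mathcal C^{j-|\omega|}f'\Big(a_\omega+\sum_{i\in\omega}x_i\Big)$$
has large $U^s$ norm on $V^j$. By the induction on $s$, it correlates with a polynomial phase of degree at most $s-1$. The factors with $\omega\neq\{1,\dots,j\}$ omit a variable, and a translation removes the remaining shift.
\end{proof}

With $j=1$ and $f'=f$, this is the conclusion of Theorem \ref{bounded}. It remains to show that $(Y_{j+1})$ implies $(Y_j)$.

We first replace $f$ by a function with essentially only one symbol. Let $D(v)$ be the box norm dual function of $F(v):=f(\sum v_i)e(-M(v))$, so that $\E F\overline D$ is the $2^s$th power of the box norm. It is an average of cylinder functions and has large $L^2$ norm. The alternating sum of $M$ over a box depends only on the side lengths. Hence
$$D(v)=f^*(v_1+\dots+v_s)e(-M(v))$$
for a $1$-bounded $f^*$ of period $O(1)$. We deduce three facts.
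\begin{itemize}
\item[(D1)] The function $f^*$ has symbol $M$.
\item[(D2)] Every symbol $M'$ of $f^*$ satisfies $M'\sim M$.
\item[(D3)] For $N>s$, the function $f^*(v_1+\dots+v_N)$ is an average of cylinder functions.
\end{itemize}

Assume $(Y_{j+1})$. By Lemma \ref{young}, $f^*(x+y+z_2+\dots+z_j)e(-\rho)$ is biased. Duplicate each $z_i$ by Cauchy--Schwarz, and regard $z=(z_i^0,z_i^1)_i$ as a parameter. For a dense set of $z$, the function $f_z(x+y)e(-B)$ is biased, where
$$f_z(x):=\prod_\omega\mathcal C^{|\omega|}f^*\Big(x+\sum_iz_i^{\omega_i}\Big),\qquad B:=\sum_\omega(-1)^{|\omega|}\rho(x,y,z^\omega).$$
Proposition \ref{twisted} gives a family $P$ with $\E_z\|f_ze(-P)\|_{U^2}^4$ large. Expand this as an average over boxes, and fix one of the two copies of each variable. We obtain a polynomial $P$ on $V^j$ of degree $O(1)$ such that
\begin{equation}\label{final}
f^*(x+y+z_2+\dots+z_j)\,e(-P(x+y,z_2,\dots,z_j))\quad\text{is biased.}
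\end{equation}

We now lower the degree of $P$. Delete the monomials of degree at most $1$ in the first variable, and those that omit some $z_i$. They contribute only cylinder functions to \eqref{final}. Let $N:=\max(s,\deg P)$. For a composition $\lambda$ of $N$ into $j$ positive parts with $\lambda_1\geq2$, let $\sigma_\lambda$ be the $N$-linear form obtained by differentiating $P$ exactly $\lambda_i$ times in its $i$th variable. It is invariant under $\prod_iS_{\lambda_i}$. Applying (B2) to \eqref{final} shows that
\begin{equation}\label{sigma}
f^*(v_1+\dots+v_N)e(-\sigma_\lambda(v))\quad\text{is biased.}
\end{equation}

Suppose that $N>s$. By (D3), $\sigma_\lambda\sim0$ for every such $\lambda$. The $N$th derivative of $P$ is a bounded sum of these forms, so $\E\,e(d^NP)$ is large. By Lemma \ref{bv} and Corollary \ref{descent}(i), $P$ is a function of a short list of polynomials of degree less than $N$. Fourier expansion then gives \eqref{final} for a polynomial of degree less than $N$.

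After $O(1)$ repetitions we have $N=s$. Now \eqref{sigma} and (D2) give $\sigma_\lambda\sim M$. Since $j<s$, every composition of $s$ into $j$ parts has a part at least $2$. Permuting the variables and using $M\sim M^\sigma$, we obtain $(Y_j)$. This proves Theorem \ref{bounded}. \qed

\section{Concluding the proof of the inverse theorem}

We prove Theorem \ref{main}. Let $n$ be the rank of $G$, and lift $f$ to $V=\Z^n$. The Gowers inner product
$$\E_{x,h}\prod_{\omega\in\{0,1\}^{s+1}}\mathcal C^{|\omega|}f_\omega(x+\omega\cdot h)$$
is large when every $f_\omega$ equals $f$. We replace the $f_\omega$ with $\omega\neq0$ by nilsequences, one at a time, keeping the inner product large. This use of dual functions is called stashing in \cite{manners-stash}.

Up to conjugation, the inner product is $\E f_\omega\overline D$, where $D$ is $1$-bounded and determined by the other functions. So $\E|D|^2$ is large. This is the inner product with $D$ in place of $f_\omega$, and so $\|D\|_{U^{s+1}}$ is large by the Gowers--Cauchy--Schwarz inequality.

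By Theorem \ref{reduce} there is a nilsequence $\chi$ such that
$$g_0(x):=\E_y(D\overline\chi)(x+Qy)$$
has large $L^2$ norm. Since $\E\chi g_0\overline D=\E|g_0|^2$, the same inequality shows that $\|\chi g_0\|_{U^{s+1}}$ is large. By Lemma \ref{cells}, so is $\|g_0\|_{U^{s+1}}$.

The function $g_0$ has period $Q$, so by Theorem \ref{bounded} it correlates with some $e(P)$. Hence, for some $y$, the function $D$ correlates with the nilsequence $\chi(x)e(P(x-Qy))$. We take this as the new $f_\omega$.

When all the replacements have been made, fix a suitable $h$. Then $f$ has large correlation with a product of $2^{s+1}-1$ translated and conjugated nilsequences. This product is a nilsequence $F(g(x)\Gamma_w)$. Let $N'$ be a common multiple of the exponent of $G$ and a period of $g(x)\Gamma_w$, and put $G':=(\Z/N'\Z)^n$. Cubes in $G'$ lift to $V$, so $g$ descends to a polynomial map on $G'$. This proves Theorem \ref{main}. \qed

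\begin{thebibliography}{99}\small
\bibitem{akklr} N. Alon, T. Kaufman, M. Krivelevich, S. Litsyn and D. Ron, \emph{Testing Reed--Muller codes}, IEEE Trans. Inform. Theory 51 (2005).
\bibitem{btz} V. Bergelson, T. Tao and T. Ziegler, \emph{An inverse theorem for the uniformity seminorms associated with the action of $\mathbb{F}_p^\infty$}, Geom. Funct. Anal. 19 (2010).
\bibitem{bv} A. Bogdanov and E. Viola, \emph{Pseudorandom bits for polynomials}, SIAM J. Comput. 39 (2010).
\bibitem{cgs-free} P. Candela, D. Gonz\'alez-S\'anchez and B. Szegedy, \emph{Free nilspaces, double-coset nilspaces, and Gowers norms}, arXiv:2305.11233.
\bibitem{cgs-proj} P. Candela, D. Gonz\'alez-S\'anchez and B. Szegedy, \emph{An inverse theorem for all finite abelian groups via nilmanifolds}, arXiv:2512.17468.
\bibitem{cgs-jt} P. Candela, D. Gonz\'alez-S\'anchez and B. Szegedy, \emph{A proof of the Jamneshan--Tao conjecture by embedding nilspaces in nilmanifolds}, arXiv:2611.17567.
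\bibitem{cs} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010).
\bibitem{gowers} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).
\bibitem{gm} W. T. Gowers and L. Mili\'cevi\'c, \emph{An inverse theorem for Freiman multi-homomorphisms}, arXiv:2002.11667.
\bibitem{gp} B. Green and S. Peluse, \emph{A polynomial inverse theorem for the $U^4(\mathbf{F}_p^n)$-norm}, arXiv:2612.13906.
\bibitem{gt} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. 51 (2008).
\bibitem{gtz} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{hk} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).
\bibitem{jst} A. Jamneshan, O. Shalom and T. Tao, \emph{Polynomial towers and inverse Gowers theory for bounded-exponent groups}, arXiv:2601.00961.
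\bibitem{jt} A. Jamneshan and T. Tao, \emph{The inverse theorem for the $U^3$ Gowers uniformity norm on arbitrary finite abelian groups: Fourier-analytic and ergodic approaches}, Discrete Anal. 2023:11.
\bibitem{kl} T. Kaufman and S. Lovett, \emph{Worst case to average case reductions for polynomials}, Proc. FOCS 2008.
\bibitem{ks} T. Ko\'sciuszko and T. Schoen, \emph{New bounds in the Bogolyubov--Ruzsa lemma}, arXiv:2311.04125.
\bibitem{lz} A. Lampert and T. Ziegler, \emph{Relative rank and regularization}, Forum Math. Sigma 12 (2024).
\bibitem{lss} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.
\bibitem{manners} F. Manners, \emph{Quantitative bounds in the inverse theorem for the Gowers $U^{s+1}$-norms over cyclic groups}, arXiv:1811.00718.
\bibitem{manners-stash} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.
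\bibitem{may} J. P. May, \emph{Simplicial Objects in Algebraic Topology}, Van Nostrand, 1967.
\bibitem{mil-sym} L. Mili\'cevi\'c, \emph{Approximately symmetric forms far from being exactly symmetric}, Combin. Probab. Comput. 32 (2023).
\bibitem{mil-u4} L. Mili\'cevi\'c, \emph{General inverse theory for the $\mathsf{U}^4$ norm}, arXiv:2601.01682.
\bibitem{mil-uk} L. Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the $\mathsf{U}^k(\mathbb{F}_p^n)$ norm in the high characteristic}, arXiv:2609.33733.
\bibitem{sanders} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012).
\bibitem{tv} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{tz} T. Tao and T. Ziegler, \emph{The inverse conjecture for the Gowers norm over finite fields in low characteristic}, Ann. Comb. 16 (2012).
\end{thebibliography}

\end{document}
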